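\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\DeclareMathOperator{\cof}{cof}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[Sharp localized regularity and finite distortion]{Sharp localized regularity of maps of finite distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the borderline regularity of planar maps of exponentially integrable distortion, for every value of the exponent. In particular, we prove a conjecture of Hirviniemi, Prause and Saksman. We also prove an area distortion theorem for maps of merely integrable distortion, in which radial maps are extremal up to an absolute constant. The results remain true in dimension three and in all even dimensions.
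\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Let $\Omega\subset\R^n$ be a domain. A map $f:\Omega\to\R^n$ has \emph{finite distortion} if

\smallskip

(i) $f\in W^{1,1}_{loc}(\Omega)$,

\smallskip

(ii) the Jacobian $J_f$ is non-negative and locally integrable,

\smallskip

(iii) $|Df|^n=K_fJ_f$ a.e., for a measurable function $1\le K_f<\infty$.

\smallskip

\noindent Here $|Df|$ is the operator norm, and we put $K_f=1$ where $Df=0$. Injectivity is not assumed unless stated. We write
\[
\ell_f:=\log(e+|Df|^n).
\]
Our main concern is the planar case, and the class of maps for which
\begin{equation}\label{eq:exp}
e^{pK_f}\in L^1_{loc}\qquad\text{for some } p>0.
\end{equation}
The theory of these maps goes back to David \cite{Da}; see \cite{AIM,HK,IM2} for general accounts.

Astala, Gill, Rohde and Saksman \cite{AGRS} proved that for $n=2$ condition \eqref{eq:exp} implies $\ell_f^{\beta-1}|Df|^2\in L^1_{loc}$ when $\beta<p$, but not when $\beta=p$. In higher dimensions the analogous result was obtained in \cite{FKZ} for $\beta<c(n)p$, with an unspecified constant $c(n)$. The planar borderline case was taken up by Hirviniemi, Prause and Saksman \cite{HPS}. They showed that for every $\varepsilon>0$
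\begin{equation}\label{eq:hps1}
\frac{|Df|^2}{\log^{4+\varepsilon}(e+K_f)}\in L^1_{loc}\qquad\text{if } p=1,
\end{equation}
and that for general $p$
\begin{equation}\label{eq:hps2}
\frac{|Df|^2\log^{p-1}(e+|Df|)}{[\log\log(10+|Df|)]^{1+3p+\varepsilon}}\in L^1_{loc}.
\end{equation}
They conjectured that both $4+\varepsilon$ and $1+3p+\varepsilon$ can be replaced by $1+\varepsilon$, and verified this for radial maps. Their model was the estimate $(K-K_f)|Df|^{2K/(K-1)}\in L^1_{loc}$ of \cite{AIPS} for planar $K$-quasiconformal maps. We know of no later improvement of \eqref{eq:hps1} or \eqref{eq:hps2}.

Our main result proves the conjecture and finds the exact condition on the weight. The proof works beyond the plane, and throughout the paper we assume that
\begin{equation}\label{eq:dim}
n \text{ is even,}\quad\text{or}\quad n=3.
\end{equation}

\begin{theorem}\label{thm:main}
Let $p>0$ and let $w:[1,\infty)\to[0,\infty)$ be non-increasing. If
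\begin{equation}\label{eq:dini}
\int_1^\infty w(t)\,\frac{dt}{t}<\infty,
\end{equation}
then every map of finite distortion satisfying \eqref{eq:exp} has
\[
K_f^{p-1}w(K_f)\,|Df|^n\in L^1_{loc}\qquad\text{and}\qquad \ell_f^{p-1}w(\ell_f)\,|Df|^n\in L^1_{loc}.
\]
If \eqref{eq:dini} fails, both conclusions fail for a radial homeomorphism satisfying \eqref{eq:exp}.
\end{theorem}

The conjecture of \cite{HPS} follows by taking $n=2$ and $w(t)=\log^{-1-\varepsilon}(e+t)$. The next theorem shows that the weight $w$ is needed only where $pK_f$ is asymptotic to $\ell_f$. It is the direct counterpart of the estimate of \cite{AIPS}.

\begin{theorem}\label{thm:loc}
Every map of finite distortion satisfying \eqref{eq:exp} has
\[
\Big|\frac{\ell_f}{K_f}-p\Big|\;\ell_f^{p-1}|Df|^n\in L^1_{loc}.
\]
This is false in general if the first factor is raised to a power $\theta\in(0,1)$.
\end{theorem}

For instance, if $p=1$, then $|Df|^n$ itself is locally integrable over the set where $|\ell_f/K_f-1|\ge\varepsilon$.

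The estimate behind these theorems requires only that the distortion be integrable. Let $\B$ be the unit ball and $m$ the Lebesgue measure normalized by $m(\B)=1$. For an integrable function $K\ge1$ on $\B$ put
\[
K^{**}(s):=\sup\Big\{\frac1s\int_EK\,dm:\ m(E)=s\Big\},\qquad 0<s\le1.
\]
A homeomorphism of $\R^2$ of finite distortion is \emph{principal} if it is conformal outside $\overline\B$ and $f(z)=z+O(1/|z|)$ at infinity. For $n\ge3$ we use this word for homeomorphisms of $\R^n$ of finite distortion that equal the identity outside $\B$.

\begin{theorem}\label{thm:area}
{\rm (i)} If $f$ is principal and $K_f\in L^1(\B)$, then for all Borel sets $E\subset\B$
\begin{equation}\label{eq:area}
m(f(E))\le36\exp\Big(-\int_{m(E)}^1\frac{ds}{sK_f^{**}(s)}\Big).
\end{equation}

\noindent{\rm (ii)} For every integrable $K\ge1$ on $\B$ and every $t\in(0,1)$ there are a radial principal quasiconformal map $f$ with $K_f^{**}\le K^{**}$ and a ball $E\subset\B$ with $m(E)=t$ such that
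\[
m(f(E))\ge e^{-4}\exp\Big(-\int_t^1\frac{ds}{sK^{**}(s)}\Big).
\]
\end{theorem}

For $n=2$ and bounded distortion, \eqref{eq:area} gives Astala's theorem \cite{As}. If $I=\int_\B e^{pK_f}dm<\infty$, then $K_f^{**}(s)\le p^{-1}\log(I/s)$ by Jensen's inequality, so that
\[
m(f(E))\le36\Big(\frac{\log I}{\log(I/m(E))}\Big)^{p}.
\]
In the plane such a bound was known with any exponent $\beta<p$ in place of $p$ \cite{AGRS}, and with exponent $p$ for radial maps \cite{HPS}.

It is also shown in \cite{HPS} that a planar homeomorphism with $e^{K_f^\alpha}\in L^1_{loc}$, $\alpha>1$, satisfies $|Df|^2\exp(\log^\beta(e+|Df|))\in L^1_{loc}$ for $\beta<1-1/\alpha$. We reach the borderline exponent and find the best coefficient.

\begin{theorem}\label{thm:alpha}
Let $\alpha>1$ and $p,\gamma>0$. Put $\beta=1-1/\alpha$ and $\gamma_0=p^{1/\alpha}/\beta$. The implication
\[
e^{pK_f^\alpha}\in L^1_{loc}\quad\Longrightarrow\quad|Df|^n\exp(\gamma\ell_f^\beta)\in L^1_{loc}
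\]
holds for all maps of finite distortion if and only if either $\gamma<\gamma_0$, or $\gamma=\gamma_0$ and $\alpha>2$.
\end{theorem}

For bounded distortion the same argument identifies the sharp exponent in Gehring's higher integrability theorem \cite{Ge}, in terms of the outer distortion $K_f$. See \cite{IM1,IM2} for the history of this problem.

\begin{theorem}\label{thm:qr}
Let $f$ have finite distortion with $K_f\le K$ for a constant $K>1$. Then $|Df|$ belongs locally to weak $L^{nK/(K-1)}$, and $(K-K_f)|Df|^{nK/(K-1)}\in L^1_{loc}$.
\end{theorem}

\noindent The map $x|x|^{1/K-1}$ shows that the exponent is optimal. The planar case is due to \cite{As,AIPS}.

We use neither Neumann series nor complex interpolation. Our starting point is the recent theorem of Agazzi et al.\ \cite{A+} that the planar integrand of Burkholder and \v Sver\'ak is quasiconvex. In \cite{A+} the authors also announce an extension to differential forms, with consequences for quasiconformal maps in even dimensions. We therefore claim no priority for Lemma \ref{le:L} below or for Theorem \ref{thm:qr} when $n$ is even, although we give full proofs. In dimension three both appear to be new. We have not been able to treat the remaining dimensions. Assumption \eqref{eq:dim} enters only through Lemma \ref{le:L}, and we expect the following.

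\begin{conjecture}
Theorems {\rm\ref{thm:main}--\ref{thm:qr}} also hold for odd $n\ge5$.
\end{conjecture}

In Section \ref{se:main} we deduce Theorems \ref{thm:main} and \ref{thm:loc} from Lemma \ref{le:L} and Proposition \ref{pr:decay}. The proposition is proved in Section \ref{se:decay} and the lemma in Section \ref{se:L}. Section \ref{se:rest} treats Theorems \ref{thm:area}--\ref{thm:qr}. All sharpness statements are left to Section \ref{se:radial}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:loc}}\label{se:main}

We first state our two tools. Let $Q=\R^n/\mathbb Z^n$ be the unit torus.

\begin{lemma}\label{le:L}
There is a function $L:\R^{n\times n}\to\R$ with the following properties.

\smallskip
\noindent{\rm (L1)} $L=\det$ near $0$, and $|L(A)-L(A')|\le C(1+|A|+|A'|)^{n/2-1}|A-A'|$.

\smallskip
\noindent{\rm (L2)} $\int_QL(A_0+D\varphi)\ge\det A_0$ whenever $|A_0|\le1$ and $\varphi\in C^\infty(Q,\R^n)$.

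\smallskip
\noindent{\rm (L3)} If $\det A\ge0$ and $u=|A|^{n/2}$, then
\[
\det A-L(A)\ge(u-1)_+\Big(\frac{\det A}{u}-1\Big).
\]
\end{lemma}

\noindent The right side in (L3) is read as $0$ when $u=0$. For $\lambda\ge1$ put
\[
N_\lambda(A):=\det A-\lambda^2L(\lambda^{-2/n}A).
\]
By (L3),
\begin{equation}\label{eq:Nlow}
N_\lambda(A)\ge(u-\lambda)_+\Big(\frac{\det A}u-\lambda\Big)\qquad\text{if }\det A\ge0,\quad u=|A|^{n/2}.
\end{equation}
Suppose that $|A_0|\le1$, that $F-A_0x\in W^{1,n/2}$ has compact support in an open cube $Q'$, and that $J_F\in L^1(Q')$. Then
\begin{equation}\label{eq:Nint}
\int_{Q'}N_\lambda(DF)\le\int_{Q'}(J_F-\det A_0).
\end{equation}
This follows from (L2) by scaling and mollification, since $\int_{Q'} L(DF)$ is continuous on $W^{1,n/2}$ by (L1).

The second tool is a real-variable statement. In it $m$ is the normalized Lebesgue measure on a ball $U$, and $K^{**}$ is defined with respect to $U$. For measurable $k:(0,1]\to[1,\infty)$ we write
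\[
Y_k(s):=\exp\Big(-\int_s^1\frac{dr}{rk(r)}\Big).
\]

\begin{proposition}\label{pr:decay}
Let $u\ge0$ and $K\ge1$ be measurable on $U$, and let $k\ge K^{**}$ be finite, continuous and non-increasing on $(0,1]$. Put $Y=Y_k$ and $\rho(s)=\sqrt{Y(s)/s}\ge1$. Assume that for a constant $\sigma\ge0$ and a continuous function $\delta\ge0$
\begin{equation}\label{eq:hyp}
\sigma+\int(u-\lambda)_+\Big(\frac uK-\lambda\Big)dm\le\delta(\lambda)\qquad\text{for all }\lambda\ge1,
\end{equation}
and that for some finite $C_0\ge1$
\begin{equation}\label{eq:C0}
\sigma+\int\frac{u^2}K\,dm+\int_0^1\frac{\delta(\rho(s))}{sk(s)Y(s)}\,ds\le C_0^2.
\end{equation}
Then for $0<t\le1$ we have
\begin{gather}
\sigma+\int_E\frac{u^2}K\,dm\le36C_0^2\,Y(t)\qquad\text{whenever }m(E)\le t,\label{eq:a}\\
m\{u>2\rho(t)\}\le26C_0^2\,t\,k(t),\label{eq:b}\\
\int_0^1\int_{\{u>2\rho(s)\}}\Big(\frac1K-\frac1{k(s)}\Big)_+dm\,\frac{ds}{s^2}\le25C_0^2.\label{eq:c}
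\end{gather}
\end{proposition}

To connect the two tools we recall some standard facts. Let $f$ have finite distortion and satisfy \eqref{eq:exp}. Then $|Df|^n/\ell_f\le C(J_f+e^{pK_f})$ is locally integrable, and $f$ is continuous \cite{IKO}. Moreover, $J_f$ coincides with the distributional Jacobian; see \cite{Gr} or \cite[Chapter 7]{IM2}. That is, for every test function $\phi$ and every $i$,
\begin{equation}\label{eq:Det}
\int\phi J_f=-\int f^i\,df^1\wedge\dots\wedge df^{i-1}\wedge d\phi\wedge df^{i+1}\wedge\dots\wedge df^n.
\end{equation}
Fix a ball $U\Subset\Omega$, and let $U'$ be the concentric ball of half the radius. It suffices to prove the local statements on $U'$.

\begin{lemma}\label{le:cut}
There is $0\le\eta\in C_0^\infty(U)$, equal to a positive constant on $U'$, such that $u=(\eta|Df|)^{n/2}$ and $K=K_f$ have the following property. If $u\in L^r$ for some $r>2-2/n$, then \eqref{eq:hyp} holds with $\sigma=0$ and $\delta(\lambda)=C\lambda^{2-2/n-r}$.
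\end{lemma}

\begin{proof}
By (L1) there are $c,C>0$, independent of $\lambda\ge1$, such that $N_\lambda(A)=0$ for $|A|\le2c\lambda^{2/n}$ and $|\nabla N_\lambda(A)|\le C|A|^{n-1}$ for a.e.\ $A$. Choose $\eta$ so small that $|f||\nabla\eta|\le c$, and let $F=\eta f$. Since $DF=\eta Df+f\otimes\nabla\eta$, we get
\[
|N_\lambda(DF)-N_\lambda(\eta Df)|\le Cu^{2-2/n}\chi_{\{u>c^{n/2}\lambda\}}\le C\lambda^{2-2/n-r}u^r.
\]
The Jacobian of $F$ is the sum of $\eta^nJ_f$ and $n$ integrable terms containing $d\eta$. By \eqref{eq:Det} with $\phi=\eta^n$, each of these has integral $-\frac1n\int\eta^nJ_f$. Hence $\int J_F=0$, and \eqref{eq:Nint} with $A_0=0$ gives $\int N_\lambda(DF)\le0$. It remains to apply \eqref{eq:Nlow} to $\eta Df$, whose determinant is $u^2/K$.
\end{proof}

Suppose now that $e^{pK_f^\alpha}\in L^1_{loc}$ with $\alpha\ge1$. By Jensen's inequality, $K_f^{**}$ is bounded by
\begin{equation}\label{eq:k}
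k(s)=\Big(\frac1p\log\frac Is\Big)^{1/\alpha}\qquad\text{for any }I\ge\int_Ue^{pK_f^\alpha}dm.
\end{equation}
We take $I$ so large that $k\ge4n$. Then $Y(s)\ge s^{1/(4n)}$. Since $u\in L^r$ for all $r<2$, Lemma \ref{le:cut} allows $\delta(\lambda)=C\lambda^{-1/n}$, and
\[
\delta(\rho(s))/Y(s)=Cs^{\frac1{2n}}Y(s)^{-1-\frac1{2n}}\le Cs^{\frac1{8n}}.
\]
Thus \eqref{eq:C0} holds, and Proposition \ref{pr:decay} applies with the function \eqref{eq:k}.

In the rest of this section $\alpha=1$, so that $Y(s)=(\log I/\log(I/s))^p$. We abbreviate $K=K_f$ and $\ell=\ell_f$, and all sets are taken inside $U'$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T\ge1$. Since $e^{pK}$ and $e^{\ell/n}$ are integrable, we have $m\{K\ge T\}\le Ie^{-pT}$ and $m\{\ell\ge T\}\le Ce^{-T/n}$. On $U'$ the function $u^2/K$ is a constant multiple of $J_f$, so \eqref{eq:a} yields
\[
\int_{\{K\ge T\}}J_f+\int_{\{\ell\ge T\}}J_f\le CT^{-p}.
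\]
As $|Df|^n=KJ_f$, it follows that $\int_{\{T\le K<2T\}}|Df|^n\le CT^{1-p}$. Splitting according to whether $K\le3T/p$ or not, we also get
\[
\int_{\{T\le\ell<2T\}}|Df|^n\,dm\le\frac{3T}p\int_{\{\ell\ge T\}}J_f\,dm+e^{2T}Ie^{-3T}\le CT^{1-p}.
\]
Take $T=2^j$ and sum over $j\ge0$. Both integrals in the theorem are then at most $C\sum_jw(2^j)$, which is finite by \eqref{eq:dini}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
The integrand is bounded where $\ell$ is bounded, so we consider only points where $\ell$ is large. At such a point put $s_0=C_1e^{-\ell}\ell^{-p}$, where $C_1$ is a constant. Once $\ell$ is large in terms of $C_1$, we have $2s_0\le e^{-\ell}$. For $s\in[s_0,2s_0]$ this gives
\[
k(s)\ge\ell/p\qquad\text{and}\qquad\rho(s)^2\le(\log I)^pe^\ell/C_1.
\]
Since $u^2\ge ce^\ell$ at our point, a sufficiently large $C_1$ ensures that $u>2\rho(s)$ for these $s$. Now $\int_{s_0}^{2s_0}s^{-2}ds=e^\ell\ell^p/(2C_1)$, so \eqref{eq:c} and Fubini's theorem show that $(1/K-p/\ell)_+\,\ell^pe^\ell$ is integrable. This settles the set where $\ell/K\ge p$.

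Where $\ell<pK\le\ell+\sqrt\ell$ we have $|\ell/K-p|\le p\ell^{-1/2}$, and Theorem \ref{thm:main} applies with $w(t)=t^{-1/2}$. Where $pK>\ell+\sqrt\ell$ the integrand is at most $p\ell^{p-1}e^\ell\le Ce^{pK}$.
\end{proof}

\section{Decay of the truncated Jacobian}\label{se:decay}

The proof of Proposition \ref{pr:decay} rests on a monotonicity formula, whose error term is controlled by the estimate \eqref{eq:a} itself.

\begin{proof}[Proof of Proposition \ref{pr:decay}]
By the Cauchy--Schwarz inequality $u$ is integrable. Hence
\[
H(s):=\sigma+\int\frac{(u-\rho(s))_+^2}{K}\,dm
\]
is a $C^1$ function on $(0,1]$. Since $(u-\rho)/K=(u/K-\rho)+\rho(1-1/K)$, assumption \eqref{eq:hyp} gives
\[
H\le\delta(\rho)+\rho\int(u-\rho)_+\Big(1-\frac1K\Big)dm.
\]
Using $sY'=Y/k$, $2s\rho'=-(1-1/k)\rho$ and $Y=s\rho^2$, we obtain
\begin{align*}
-\Big(\frac HY\Big)'&=\frac1{sY}\Big[\frac Hk-\Big(1-\frac1k\Big)\rho\int\frac{(u-\rho)_+}K\,dm\Big]\\
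&\le\frac{\delta(\rho)}{skY}+\frac1{s^2\rho}\int(u-\rho)_+\Big(\frac1k-\frac1K\Big)dm.
\end{align*}
Integrating over $(t,1)$ and using \eqref{eq:C0}, we find that
\begin{equation}\label{eq:mono}
\frac{H(t)}{Y(t)}+P(t)\le C_0^2+R(t),
\end{equation}
where
\[
P(t)=\int_t^1\!\!\int(u-\rho)_+\Big(\frac1K-\frac1k\Big)_+dm\frac{ds}{s^2\rho},\qquad
R(t)=\int_t^1\!\!\int u\Big(\frac1k-\frac1K\Big)_+dm\frac{ds}{s^2\rho}.
\]

Fix $t$ and define the finite number $\Gamma\ge0$ by
\[
\Gamma^2:=\sup\Big\{\frac1{Y(s)}\Big(\sigma+\int_E\frac{u^2}K\,dm\Big):\ t\le s\le1,\ m(E)\le s\Big\}.
\]
We claim that $R(t)\le4\Gamma$. For $T\ge k(1)$ let $s_T$ be the smallest $s\in[t,1]$ with $k(s)\le T$. The mean of $K$ over any set of measure $s_T$ is at most $T$. Therefore $m\{K>T\}\le s_T$ and $\int_{\{K>T\}}K\,dm\le Ts_T$. By the Cauchy--Schwarz inequality,
\[
\int_{\{K>T\}}u\,dm\le\Gamma\sqrt{Ts_TY(s_T)}.
\]
As $Y$ is increasing, we also have
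\[
\int_{s_T}^1\frac{ds}{s^2\rho}=\int_{s_T}^1\frac{ds}{s^{3/2}\sqrt{Y(s)}}\le\frac2{\sqrt{s_TY(s_T)}}.
\]
Write $(1/k-1/K)_+=\int_k^\infty\chi_{\{K>T\}}T^{-2}dT$. Then Fubini's theorem gives
\[
R(t)=\int_{k(1)}^\infty\Big(\int_{s_T}^1\frac{ds}{s^2\rho}\Big)\Big(\int_{\{K>T\}}u\,dm\Big)\frac{dT}{T^2}\le2\Gamma\int_1^\infty\frac{dT}{T^{3/2}}=4\Gamma,
\]
as claimed.

Let $t\le s\le1$ and $m(E)\le s$. Since $u\le(u-\rho(s))_++\rho(s)$ and $R(s)\le R(t)$, Minkowski's inequality and \eqref{eq:mono} yield
\[
\Big(\sigma+\int_E\frac{u^2}K\,dm\Big)^{1/2}\le\sqrt{H(s)}+\rho(s)\sqrt s\le\sqrt{Y(s)}\Big(\sqrt{C_0^2+4\Gamma}+1\Big).
\]
As $C_0\ge1$, the number $x=\Gamma/C_0$ therefore satisfies $x\le1+\sqrt{1+4x}$. Thus $x\le6$, which proves \eqref{eq:a}.

Returning to \eqref{eq:mono}, we get $H(t)/Y(t)+P(t)\le25C_0^2$ for every $t$. Letting $t\to0$ gives \eqref{eq:c}. Finally, the part of $\{u>2\rho(t)\}$ where $K\le k(t)$ has measure at most $k(t)H(t)/\rho(t)^2\le25C_0^2tk(t)$, while $m\{K>k(t)\}\le t$. This proves \eqref{eq:b}.
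\end{proof}

\section{Proof of Lemma \ref{le:L}}\label{se:L}

We need a truncation lemma for closed forms. For gradients of scalar functions in the plane it appears in \cite{A+}, and we take from there the two key ideas: to project the potential in $L^2$, and to compare the result with its translates. In order to treat systems we replace the constraint by a penalty, a classical device for variational inequalities. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product of forms and of matrices.

\begin{lemma}\label{le:trunc}
Let $\Theta$ be a smooth closed $\R^N$-valued $q$-form on $Q$, $q\ge1$, whose mean $\Theta_0$ satisfies $\|\Theta_0\|\le r$. For every $\varepsilon>0$ there is a form $\omega=\Theta_0+d\zeta\in L^4(Q)$, with $\zeta\in W^{1,2}(Q)$, such that

\smallskip
{\rm (a)} $\int_Q(\|\omega\|-r)_+^4\le C\varepsilon$, with $C$ independent of $\varepsilon$;

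\smallskip
{\rm (b)} $\int_Q\langle\Theta-\omega,\omega\rangle\ge0$;

\smallskip
{\rm (c)} $\omega=\Theta$ a.e.\ on $\{\|\omega\|\le r\}$.
\end{lemma}

\begin{proof}
Let $X$ be the space of $(q-1)$-forms $\zeta\in W^{1,2}(Q)$ with mean zero, $d^*\zeta=0$ and $d\zeta\in L^4$. By Fourier series, these forms are orthogonal to all closed forms, we have $\int\langle\nabla\xi,\nabla\zeta\rangle=\int\langle d\xi,d\zeta\rangle$ on $X$, and $\Theta=\Theta_0+d\psi$ for a smooth $\psi\in X$.

Put $g(v)=(4\varepsilon)^{-1}(\|v\|-r)_+^4$, and let $\zeta$ minimize over $X$ the convex and coercive functional
\[
\int_Q\tfrac12\|\psi-\zeta\|^2+g(\Theta_0+d\zeta).
\]
Comparison with $\zeta=0$ gives (a). With $h=\psi-\zeta$ and $\Sigma=\nabla g(\omega)\in L^{4/3}$, the Euler--Lagrange equation reads
\[
\int\langle h,\xi\rangle=\int\langle\Sigma,d\xi\rangle,\qquad\xi\in X.
\]
Both sides vanish for smooth closed $\xi$, so $h=d^*\Sigma$ in the sense of distributions.

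Let $\Delta_yv=v(\cdot+y)-v$. Testing with $\xi=\Delta_{-y}\Delta_y\zeta$ and using the convexity of $g$, we get
\begin{equation}\label{eq:transl}
\int\langle\Delta_yh,\Delta_y\zeta\rangle=\int\langle\Delta_y\Sigma,\Delta_y\omega\rangle\ge0.
\end{equation}
Take $y=te_i$, divide by $t^2$, let $t\to0$ and sum over $i$. This gives $\int\langle dh,d\zeta\rangle\ge0$. Since $dh=\Theta-\omega$ has mean zero, (b) follows.

Next, $\Delta_y\Sigma=S\Delta_y\omega$, where $S$ is the mean of $D^2g$ over a segment. The matrix $S$ is symmetric and non-negative, and $|S|\le C_\varepsilon b^2$ with $b=\|\omega\|+\|\omega(\cdot+y)\|$. Hence
\[
\|\Delta_y\Sigma\|^2\le C_\varepsilon b^2\langle\Delta_y\Sigma,\Delta_y\omega\rangle.
\]
The left side of \eqref{eq:transl} is $O(|y|^2)$ and $b$ is bounded in $L^4$. By H\"older's inequality, $\Delta_y\Sigma$ is $O(|y|)$ in $L^{4/3}$, so $\Sigma\in W^{1,4/3}$. The derivatives of a Sobolev function vanish a.e.\ on its zero set. On $\{\|\omega\|\le r\}$ we have $\Sigma=0$, hence $h=d^*\Sigma=0$ a.e., and hence $dh=0$ a.e. This is (c).
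\end{proof}

In dimension three we also need an algebraic inequality. For $3\times3$ matrices put
\begin{equation}\label{eq:G}
G(A,M):=\det M+\tfrac12\langle A-M,\,M+\cof M\rangle,
\end{equation}
where the cofactor matrix $\cof M$ is the gradient of $\det$ at $M$.

\begin{lemma}\label{le:alg}
If $\det A\ge0$, $\|M\|^2=3$ and $c=\max(1,|A|)$, then
\[
G(A,M)\le2(c-1)+c^{-2}\det A.
\]
\end{lemma}

\begin{proof}
We first show that for real numbers with $x^2+y^2+z^2=3$
\begin{equation}\label{eq:xyz}
(1+x)(y+z)\le3+xyz.
\end{equation}
Note that $|xyz|\le1$. If $x<-1$, then $|y+z|\le2$ and the left side is at most $2(\sqrt3-1)<2$. Otherwise write $(x,y,z)=(1+x',1+y',1+z')$ and
\[
v:=-(x'+y'+z')=\tfrac12(x'^2+y'^2+z'^2)\ge|y'z'|.
\]
The right side of \eqref{eq:xyz} minus the left side equals $v+xy'z'$. This is non-negative if $|x|\le1$. It is also non-negative if $x>1$, because then
\[
v+y'z'=\tfrac12x'^2+\tfrac12(y'+z')^2\ge x'|y'+z'|=x'(v+x')\ge x'|y'z'|.
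\]
So \eqref{eq:xyz} holds. Changing the signs of two variables does not affect $xyz$, and the four resulting inequalities together say that
\begin{equation}\label{eq:xyz2}
|y+xz|+|z+xy|\le3+xyz.
\end{equation}

Write $M=O_1\operatorname{diag}(x,y,z)O_2$ with $O_1,O_2\in SO(3)$, and put $D=3+\det M\le4$. The singular values $\nu_i$ of $M+\cof M$ are $|x+yz|$, $|y+xz|$ and $|z+xy|$ in some order. By \eqref{eq:xyz2} and symmetry, $\nu_i+\nu_j\le D$ for $i\ne j$. Consequently $\nu_1+\nu_2+\nu_3\le\frac32D$.

Let $a_i\in[0,c]$ be the singular values of $A$, ordered like the $\nu_i$. By von Neumann's trace inequality,
\[
2G(A,M)=\langle A,M+\cof M\rangle-D\le\sum a_i\nu_i-D.
\]
It thus suffices to show that
\[
\sum a_i\nu_i-D-2c^{-2}a_1a_2a_3\le4(c-1)\qquad\text{for all }(a_1,a_2,a_3)\in[0,c]^3.
\]
The left side is affine in each $a_i$, so we need only check the vertices. At $(c,c,c)$ it is at most $(\frac32c-1)D-2c\le4(c-1)$. At the other vertices it is at most $(c-1)D\le4(c-1)$.
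\end{proof}

\begin{proof}[Proof of Lemma \ref{le:L}]
\emph{The case $n=2q$.} With $u=|A|^q$, define $L(A)=\det A$ if $u\le1$, and $L(A)=u+\det A/u-1$ if $u>1$. For $n=2$ this is the integrand of \cite{A+}. Property (L1) is immediate, and (L3) holds with equality.

To prove (L2), let $F=A_0x+\varphi$, $J=J_F$, $u=|DF|^q$ and $\Theta=dF^1\wedge\dots\wedge dF^q$. Define the $q$-form $\Xi$ by
\[
\langle\xi,\Xi\rangle\,dx=\xi\wedge dF^{q+1}\wedge\dots\wedge dF^n .
\]
Then $\langle\Theta,\Xi\rangle=J$ and $\|\Xi\|\le u$. Moreover, with $J/u=0$ where $u=0$,
\begin{equation}\label{eq:sum}
\|\Theta+\Xi\|\le u+J/u.
\end{equation}
Indeed, $\Theta+\Xi$ is the image of a unit covector under the operator $\mathcal P+*^{-1}\mathcal P*$, where $\mathcal P$ is the pull-back of $q$-covectors by $DF(x)$. Rotations commute with the Hodge star $*$, so to compute the norm of this operator we may assume that $DF(x)$ is diagonal. The operator is then diagonal, and its entries are sums of two complementary $q\times q$ minors. If $s$ is the larger modulus of two such minors, then $\sqrt{|J|}\le s\le u$, and the entry has modulus $s+J/s\le u+J/u$.

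The mean of $\Theta$ has norm at most $|A_0|^q\le1$. Take $\omega$ from Lemma \ref{le:trunc} with $r=1$, and put
\[
\Phi(\omega)=\langle\omega,\Xi\rangle+\langle\Theta-\omega,\omega\rangle.
\]
As $\Theta-\omega$ is exact, $\int\langle\omega,\Xi\rangle=\int J=\det A_0$. So (b) gives $\int\Phi(\omega)\ge\det A_0$.

Where $\|\omega\|\le1$ we have $\omega=\Theta$ by (c). There $\Phi(\omega)=J\le\|\Xi\|\le u$, which implies $\Phi(\omega)\le L(DF)$. Where $\|\omega\|>1$, put $\hat\omega=\omega/\|\omega\|$. By \eqref{eq:sum},
\[
\Phi(\hat\omega)\le u+J/u-1=J-(u-1)(J/u-1)\le L(DF),
\]
where for $u\le1$ we used $J/u\le u$. Finally, $|\Phi(\omega)-\Phi(\hat\omega)|\le C(\|\omega\|-1)\|\omega\|$ on this set, and by (a) the integral of this error tends to $0$ with $\varepsilon$. This proves (L2).

\smallskip

\emph{The case $n=3$.} The function $L_1(A)=\max\{G(A,M):\|M\|^2=3\}$ is Lipschitz, and $L_1(0)\le-1$. If $\|A\|^2=3$, then $L_1(A)\ge G(A,A)=\det A$. Therefore
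\[
L_0(A):=\begin{cases}\max\{L_1(A),\det A\},&\|A\|^2\le3,\\ L_1(A),&\|A\|^2>3,\end{cases}
\]
is Lipschitz and equals $\det$ near $0$.

We claim that $L_0$ satisfies (L2). Apply Lemma \ref{le:trunc} with $r=\sqrt3$ to the $\R^3$-valued $1$-form $A=A_0+D\varphi$. We obtain $M=A_0+D\zeta$ with $\zeta\in W^{1,4}(Q)$. The determinant is a null Lagrangian, so $\int\det(M+t(A-M))=\det A_0$ for all $t$. In particular, $\int\det M=\det A_0$ and $\int\langle A-M,\cof M\rangle=0$. Together with (b) and \eqref{eq:G} this gives
\[
\int_QG(A,M)\ge\det A_0.
\]
Where $\|M\|\le r$ we have $M=A$, and $G(A,M)=\det A\le L_0(A)$. Elsewhere, comparison with $rM/\|M\|$ gives $G(A,M)\le L_0(A)+C(\|M\|-r)\|M\|^2$. The claim follows from (a) as $\varepsilon\to0$.

Let $\det A\ge0$, $a=|A|>0$ and $c=\max(1,a)$. If $\|A\|^2\le3$, then $\det A\le1$, so $(1-c^{-2})\det A\le2(c-1)$. Combining this with Lemma \ref{le:alg}, we see that $L_0(A)\le2(c-1)+c^{-2}\det A$ in all cases. After scaling by $\mu\ge1$ this reads
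\begin{equation}\label{eq:L0}
\det A-\mu^3L_0(A/\mu)\ge\Big(1-\frac{\mu^2}{a^2}\Big)_+\det A-2\mu^2(a-\mu)_+.
\end{equation}

Let $\varpi$ be the probability measure on $[1,\infty)$ consisting of an atom of mass $\frac34$ at $1$ and the density $\frac38\mu^{-5/2}$. We define
\[
L(A):=\int\mu^3L_0(A/\mu)\,d\varpi(\mu).
\]
Property (L2) is inherited from $L_0$. The integrand equals $\det A$ in a fixed neighbourhood of $0$, and its gradient is at most $C\min(\mu,|A|)^2$. The $\varpi$-integral of this bound is at most $C(1+|A|)^{1/2}$, which gives (L1). Direct integration shows that
\[
\int\Big(1-\frac{\mu^2}{a^2}\Big)_+d\varpi=(1-a^{-3/2})_+,\qquad\int2\mu^2(a-\mu)_+\,d\varpi=(a^{3/2}-1)_+.
\]
Hence (L3) follows from \eqref{eq:L0}.
\end{proof}

\section{Proof of Theorems \ref{thm:area}, \ref{thm:alpha} and \ref{thm:qr}}\label{se:rest}

\begin{proof}[Proof of Theorem \ref{thm:area}{\rm (i)}]
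Put $K=K_f$ and $u=|Df|^{n/2}=\sqrt{KJ_f}$. Then $u$ is locally integrable, so $f\in W^{1,n/2}_{loc}$. A Sobolev homeomorphism satisfies $\int_EJ_f\,dm\le m(f(E))$ for all Borel sets $E$; see \cite[Appendix A]{HK}. Hence
\[
\sigma:=m(f(\overline\B))-\int_\B J_f\,dm\ge0.
\]
Applying the same inequality to $\overline\B\setminus E$ gives
\begin{equation}\label{eq:sing}
m(f(E))\le\sigma+\int_E\frac{u^2}K\,dm,\qquad E\subset\B.
\end{equation}
Moreover, $\sigma+\int_\B u^2/K\,dm=m(f(\overline\B))\le1$. For $n=2$ this is the classical area theorem.

Let $\lambda>1$. For $n\ge3$ put $F=f$. For $n=2$ put $F(z)=z+\chi(z/R)(f(z)-z)$, where $\chi$ is a test function equal to $1$ near $\overline\B$. We take $R>1$ so large that $J_F>0$ and $|DF|<\lambda$ for $|z|\ge R$. In both cases $\int_{Q'}(J_F-1)\,dm=-\sigma$ for a large cube $Q'$. In the plane this follows from Stokes' theorem, applied in $Q'\cap\{|z|>R\}$.

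By \eqref{eq:Nlow} we have $N_\lambda(DF)\ge0$ outside $\B$. Indeed, there $J_F>0$, and $DF$ is either conformal or satisfies $|DF|^{n/2}<\lambda$. So \eqref{eq:Nlow} and \eqref{eq:Nint} give \eqref{eq:hyp} on $U=\B$ with $\delta=0$. The case $\lambda=1$ follows by dominated convergence. Now apply \eqref{eq:a} with $k=K^{**}$ and $C_0=1$, and use \eqref{eq:sing}. If $m(E)=0$, let $t\to0$.
\end{proof}

\noindent\textbf{Remark.} Lusin's condition $\mathcal N$ was not assumed. It follows from \eqref{eq:area} whenever $\int_0^1ds/(sK_f^{**}(s))=\infty$.

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:alpha}]
We use Proposition \ref{pr:decay} as in Section \ref{se:main}, with the function \eqref{eq:k}. Then $Y(e^{-\tau})\asymp\exp(-\gamma_0\tau^\beta)$. For large integers $j$ consider
\[
U_j=U'\cap\{2\rho(e^{-j})<u\le2\rho(e^{-j-1})\}.
\]
By \eqref{eq:b}, $m(U_j)\le Cj^{1/\alpha}e^{-j}$. On $U_j$ we have $\ell_f\le j-\gamma_0j^\beta+C$, and by concavity $\ell_f^\beta\le j^\beta-\beta\gamma_0j^{2\beta-1}+C$. Therefore
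\[
\int_{U'}|Df|^n\exp(\gamma\ell_f^\beta)\le C+C\sum_jj^{1/\alpha}\exp\big((\gamma-\gamma_0)j^\beta-\beta\gamma\gamma_0j^{2\beta-1}\big).
\]
The series converges if $\gamma<\gamma_0$. It also converges if $\gamma=\gamma_0$ and $2\beta>1$, that is, $\alpha>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qr}]
Let $u$ be as in Lemma \ref{le:cut}; note that $u\in L^2$. For a constant $k\ge K$ put $r_k=2k/(k-1)$. Then $\rho(s)=s^{-1/r_k}$ and $1/Y=\rho^{r_k-2}$. If $u\in L^r$ with $r\ge2$, then Lemma \ref{le:cut} gives \eqref{eq:C0} whenever $r_k<r+2/n$. For these $k$, estimate \eqref{eq:b} says that $u$ is in weak $L^{r_k}$. After finitely many repetitions we may take $k=K$, which proves the first assertion. With this choice \eqref{eq:c} becomes
\[
\int\Big(\frac1{K_f}-\frac1K\Big)\big((u/2)^{r_K}-1\big)_+\,dm<\infty,
\]
and the second assertion follows.
\end{proof}

\section{Radial maps and sharpness}\label{se:radial}

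For measurable $\kappa:(0,1]\to[1,\infty)$ with $Y_\kappa(0+)=0$, define
\[
f_\kappa(x)=\frac x{|x|}\,Y_\kappa(|x|^n)^{1/n}\qquad\text{for }0<|x|\le1,
\]
and $f_\kappa(x)=x$ elsewhere. This is a principal map. Write $s=|x|^n=e^{-\tau}$. In $\B$ the distortion of $f_\kappa$ is $\kappa(s)$, and $|Df_\kappa|^n=Y_\kappa(s)/s$. Thus for radial integrands
\[
dm=e^{-\tau}d\tau\qquad\text{and}\qquad|Df_\kappa|^n\,dm=Y_\kappa\,d\tau.
\]

\begin{proof}[Sharpness in Theorems \ref{thm:main}, \ref{thm:loc} and \ref{thm:alpha}]
We specify $\kappa$ for large $\tau$ and put $\kappa=1$ otherwise. We write $f=f_\kappa$.

For $\alpha\ge1$ let $p\kappa^\alpha=\tau-2\log\tau$. Then $e^{pK_f^\alpha}\in L^1(\B)$, and $1/\kappa-(p/\tau)^{1/\alpha}$ is integrable at $\tau=\infty$.

If $\alpha=1$, then $Y_\kappa\asymp\tau^{-p}$ and $K_f\asymp\ell_f\asymp\tau$. Both integrals in Theorem \ref{thm:main} are then bounded below by $c\int^\infty w(C\tau)\,d\tau/\tau$. This is infinite when \eqref{eq:dini} fails.

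If $\alpha>1$, then $Y_\kappa\asymp\exp(-\gamma_0\tau^\beta)$ and $\ell_f=\tau-\gamma_0\tau^\beta+O(1)$. The integral in Theorem \ref{thm:alpha} has the form
\[
\int^\infty\exp\big((\gamma-\gamma_0)\tau^\beta+O(1+\tau^{2\beta-1})\big)\,d\tau.
\]
It diverges if $\gamma>\gamma_0$, and also if $\gamma=\gamma_0$ and $\alpha\le2$.

For Theorem \ref{thm:loc}, given $0<\theta<1$, let $p\kappa=\tau(1-(\log\tau)^{-1/\theta})$. Then \eqref{eq:exp} holds. Moreover $1/\kappa-p/\tau$ is integrable at infinity, so $Y_\kappa\asymp\tau^{-p}$ and $\ell_f=\tau+O(\log\tau)$. Hence $|\ell_f/K_f-p|^\theta\asymp1/\log\tau$, and the integral in question diverges like $\int^\infty d\tau/(\tau\log\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}{\rm (ii)}]
Let $K^*$ be the non-increasing rearrangement of $K$ on $(0,1)$. Then $k:=K^{**}$ satisfies $sk(s)=\int_0^sK^*$. For a non-increasing function $g\ge1$ on $(0,1)$ write $d_g(T)=|\{g>T\}|$. By Fubini's theorem,
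\begin{equation}\label{eq:layer}
\log Y_g(t)=\int_1^\infty\log\max\{t,d_g(T)\}\,\frac{dT}{T^2}.
\end{equation}

Put $V(T)=\int_{\{K>T\}}K\,dm$. Let $\kappa\ge1$ be the non-increasing function with $d_\kappa(T)=\min\{1,V(T)/T^2\}$ for $T\ge1$. Then
\[
\int_0^1(\kappa-T)_+\,ds\le\int_T^\infty V(r)\,\frac{dr}{r^2}=\frac1T\int(K-T)_+\,dm.
\]
We have $sK^{**}(s)=\inf_{T\ge1}\big(sT+\int(K-T)_+dm\big)$, and likewise for $\kappa$. Hence $\kappa^{**}\le K^{**}$.

We compare $\kappa$ with $k$ through $g=\max\{K^*,k/2\}$. If $K^*(s)>T$, then $s\le m\{K>T\}\le V(T)$. If $k(s)>2T$, then $2Ts<sk(s)\le Ts+V(T)$, and again $s\le V(T)$. Therefore $d_g(T)\le\min\{1,V(T)\}\le T^2d_\kappa(T)$, and \eqref{eq:layer} gives
\[
\log Y_g(t)\le\log Y_\kappa(t)+\int_1^\infty\frac{2\log T}{T^2}\,dT=\log Y_\kappa(t)+2.
\]
On the other hand, $sk'=K^*-k$ a.e., so
\[
\frac1g-\frac1k\le\frac{2(k-K^*)}{k^2}=2s\Big(\frac1k\Big)'.
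\]
Integrating against $ds/s$ yields $\log Y_k(t)\le\log Y_g(t)+2$. Altogether, $Y_\kappa(t)\ge e^{-4}Y_k(t)$.

Finally, let $f$ be the radial map with distortion $\kappa(\max\{s,t\})$. It is quasiconformal and satisfies $K_f^{**}\le K^{**}$. It takes the centred ball of measure $t$ onto a ball of measure $Y_\kappa(t)$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A+} A. Agazzi, K. Astala, R. Ba\~nuelos, G. Bruno, G. Cassese, D. Faraco, A. Guerra, M. Hormozi, B. Kirchheim, A. Koski, V. Kova\v c, J. Kristensen, F. Pasqualotto, I. Prause, E. Saksman, V. \v Sver\'ak, L. Sz\'ekelyhidi, R. Tione, A. Volberg and H. Yang, \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311 (2026).

\bibitem{As} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. \textbf{173} (1994), 37--60.

\bibitem{AGRS} K. Astala, J. T. Gill, S. Rohde and E. Saksman, \emph{Optimal regularity for planar mappings of finite distortion}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010), 1--19.

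\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause and E. Saksman, \emph{Burkholder integrals, Morrey's problem and quasiconformal mappings}, J. Amer. Math. Soc. \textbf{25} (2012), 507--531.

\bibitem{Da} G. David, \emph{Solutions de l'\'equation de Beltrami avec $\|\mu\|_\infty=1$}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{13} (1988), 25--70.

\bibitem{FKZ} D. Faraco, P. Koskela and X. Zhong, \emph{Mappings of finite distortion: the degree of regularity}, Adv. Math. \textbf{190} (2005), 300--318.

\bibitem{Ge} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.

\bibitem{Gr} L. Greco, \emph{A remark on the equality $\det Df=\operatorname{Det}Df$}, Differential Integral Equations \textbf{6} (1993), 1089--1100.

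\bibitem{HK} S. Hencl and P. Koskela, \emph{Lectures on mappings of finite distortion}, Lecture Notes in Math. 2096, Springer, 2014.

\bibitem{HPS} O. Hirviniemi, I. Prause and E. Saksman, \emph{Localized regularity of planar maps of finite distortion}, Rev. Mat. Iberoam. \textbf{38} (2022), 615--634.

\bibitem{IKO} T. Iwaniec, P. Koskela and J. Onninen, \emph{Mappings of finite distortion: monotonicity and continuity}, Invent. Math. \textbf{144} (2001), 507--531.

\bibitem{IM1} T. Iwaniec and G. Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. \textbf{170} (1993), 29--81.

\bibitem{IM2} T. Iwaniec and G. Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\end{thebibliography}

\end{document}
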